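\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title{Sharp character bounds for Dehn twists}
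\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the eigenvalues of a nonseparating Dehn twist in representations of the mapping class group, with no bound on the dimension. In a nontrivial irreducible unitary representation its normalized trace has modulus at most $1/\sqrt3+o(1)$, where the error tends to zero with the genus, uniformly in the representation. For projective representations the constant is $1/\sqrt2$, and no eigenspace occupies more than $3/4+o(1)$ of the space. In a nontrivial transitive action on a finite set, the twist fixes at most $1/2+o(1)$ of the points. All four constants are optimal. The main tool is an analysis of the weights of a totally symmetric set of twists.
\end{abstract}

\maketitle

\section{Introduction}

Let $S_g$ be a compact oriented surface of genus $g$ with one boundary component, let $\Mod_g$ be its mapping class group, and let $T\in\Mod_g$ be a nonseparating Dehn twist. The mapping class group of the closed surface is a quotient of $\Mod_g$, so our results apply to it as well.

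The twists about $g$ disjoint curves with connected complement form a commutative \emph{totally symmetric set} \cite{KM}: they commute, and each of their permutations is induced by a conjugation. Caplinger and Salter \cite{CS} described irreducible commutative totally symmetric sets of matrices in terms of \emph{weights}. They proposed that weights, combined with further relations in the group, should serve as a basis for the representation theory of mapping class groups. In this paper we use that idea to obtain constraints which hold in every finite dimension. Our first result is an optimal character bound.

\begin{maintheorem}\label{thm:unitary}
For every $\epsilon>0$ there is $g_0$ such that the following holds for $g\ge g_0$. Let $\rho$ be an irreducible projective unitary representation of $\Mod_g$ of finite dimension $n>1$, and let $t\in\mathrm U(n)$ represent $\rho(T)$. Then:
\begin{enumerate}
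\item $|\tr t|\le(1/\sqrt2+\epsilon)\,n$.
\item Every eigenvalue of $t$ has multiplicity at most $(3/4+\epsilon)\,n$.
\item If $\rho$ is a linear representation, then $|\tr t|\le(1/\sqrt3+\epsilon)\,n$.
\end{enumerate}
None of the three constants can be lowered.
\end{maintheorem}

The theorem applies to every finite quotient of $\Mod_g$, whether or not it is a congruence quotient, and it applies to representations with infinite image. The second result is a counterpart for arbitrary subgroups of finite index.

\begin{maintheorem}\label{thm:perm}
For every $\epsilon>0$ there is $g_0$ such that for $g\ge g_0$, in every transitive action of $\Mod_g$ on a finite set $X$ with $|X|>1$, the twist $T$ fixes at most $(1/2+\epsilon)|X|$ points. The constant $1/2$ cannot be lowered.
\end{maintheorem}

In other words, a proper subgroup of finite index contains at most about half of the nonseparating twists, counted in any finite quotient from which the subgroup is pulled back. Our last main result needs no unitarity and is explicit.

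\begin{maintheorem}\label{thm:rank}
Let $g\ge33$, and let $V$ be a finite-dimensional representation of $\Mod_g$ over an algebraically closed field, without nonzero invariant vectors. If $T$ acts diagonalizably, then each of its eigenspaces has dimension at most $\frac67\dim V$.
\end{maintheorem}

For comparison, generation by $2g+1$ twists only shows that the fixed space of $T$ has codimension at least $\dim V/(2g+1)$. Diagonalizability cannot be dropped, as $T$ acts on $H_1(S_g)$ by a transvection. The permutation action of the braid group on its strands shows that none of the theorems has an analogue for braid groups. What makes the difference is a lantern relation in which all seven twists are conjugate.

Here is a typical consequence.

\begin{corollary}\label{cor:width}
Let $g$ be sufficiently large and let $Q\neq1$ be any finite quotient of $\Mod_g$. Then all nontrivial eigenvalues of the random walk on $Q$ driven by the conjugacy class of $T$ have modulus at most $3/5$. Every element of $Q$ is the image of a product of exactly $\lceil2\ln|Q|\rceil$ right-handed nonseparating twists.
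\end{corollary}

The proofs have two parts. The first takes place in a fixed genus. We choose a weight at random, with probability proportional to its multiplicity; total symmetry makes its coordinates exchangeable. The lantern relation shows that one nontrivial coordinate forces each further coordinate to be nontrivial with probability at least $1/6$. From this we deduce that weights near the trivial weight are exponentially rare. In the second part we let $g$ tend to infinity. The limit decomposes into representations generating finite factors, and the first part guarantees that almost none of them is trivial. In a factor, the sharp constants come from a projection attached to each curve.

We do not classify the representations that attain the bounds, and our results do not cover representations in which $T$ has nontrivial Jordan blocks. The limiting argument gives no explicit value for $g_0$.

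\para{History and context}
Most work on arbitrary representations of $\Mod_g$ assumes that the dimension is small. Franks--Handel \cite{FH} and Korkmaz \cite{Kor23} treated dimensions up to $2g$, Kaufmann--Salter--Zhang--Zhong \cite{KSZZ} reached $3g-3$, and Brevidelli \cite{Bre} reached $4g-4$. Kim and Wan \cite{KW} showed that irreducible complex representations of polynomially bounded dimension factor through $\Sp_{2g}(\mathbb Z)$ in large genus. Following an exponential estimate of Brevidelli for diagonalizable twists, they also showed that $T$ is unipotent in dimension less than $2^g-1$. So the complex representations considered here all lie beyond the range of these classifications. The closest precedent for our Lemma \ref{lem:lantern} is the observation in \cite[(2.2)]{KW} that $(T-1)^2$ acts as zero if $(T_a-1)(T_b-1)$ does for all disjoint, jointly nonseparating $a,b$. The use of the lantern relation to constrain twist eigenvalues goes back to Vafa \cite{Vafa}.

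Theorem \ref{thm:unitary} is modelled on Gluck's bound for character ratios of finite groups of Lie type \cite{Gluck}, and Theorem \ref{thm:perm} on the fixed point ratio bounds of Guralnick--Magaard \cite{GM}. In the limit we use two classical ideas from the theory of the infinite symmetric group: the multiplicativity of factor traces, due to Thoma \cite{Thoma}, and Olshanski's method of taking weak limits of group elements \cite{Ol}. The projection that we construct imitates the projection onto the trivial color in a topological quantum field theory \cite{BHMV}.

\para{Organization}
Section \ref{sec:basic} fixes terminology and normalizes projective representations. Section \ref{sec:weights} studies random weights and proves Theorem \ref{thm:rank}. Section \ref{sec:factor} proves the sharp bounds in infinite genus. Section \ref{sec:proofs} deduces Theorems \ref{thm:unitary} and \ref{thm:perm} and Corollary \ref{cor:width}, and gives the extremal examples.

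\section{Basic notions}\label{sec:basic}

We refer to \cite{FM} for standard facts about mapping class groups. A \emph{curve} will always mean an isotopy class of \emph{nonseparating} simple closed curves. Twists about curves generate $\Mod_g$, and any two curves are joined by a sequence of curves in which consecutive terms meet once.

A \emph{cut system} is a tuple of disjoint curves with connected complement. Disjoint curves form a cut system exactly when they are linearly independent in $H_1(S_g;\F_2)$. The group $\Mod_g$ is transitive on cut systems of each length.

A \emph{lantern} is an orientation-preserving embedding, with connected complement, of the standard four-holed sphere, together with its boundary curves $a,b,c,d$ and three interior curves $x,y,z$ satisfying
\[
T_aT_bT_cT_d=T_xT_yT_z .
\]
Lanterns exist when $g\ge3$, and they form one orbit under $\Mod_g$. The curve $a$ forms a cut system with each of the other six curves.

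\begin{definition}[Twist family]
A \emph{twist family} assigns an invertible operator $t_c$ to each curve $c$ in such a way that
\begin{enumerate}
\item[(T1)] $t_at_bt_a^{-1}=t_{T_a(b)}$ for all curves $a,b$;
\item[(T2)] $t_at_bt_ct_d=t_xt_yt_z$ for every lantern.
\end{enumerate}
It is \emph{unitary} if all $t_c$ are unitary, and \emph{trivial} if all $t_c$ equal $1$.
\end{definition}

By (T1), every $f\in\Mod_g$ is \emph{realized} by a product $\tilde f$ of operators $t_c^{\pm1}$, in the sense that $\tilde ft_c\tilde f^{-1}=t_{f(c)}$ for all $c$. Operators attached to disjoint curves commute, and operators attached to curves meeting once satisfy the braid relation. If all $t_c$ are equal, then (T2) shows that the family is trivial.

A linear representation gives the twist family $t_c=\rho(T_c)$. Projective representations can be normalized in the usual way.

\begin{lemma}\label{lem:lift}
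Let $g\ge4$ and let $\rho:\Mod_g\to\mathrm{PU}(n)$ be a homomorphism. Then the elements $\rho(T_c)$ lift to a unitary twist family.
\end{lemma}

\begin{proof}
Fix a curve $a$ and a unitary lift $t$ of $\rho(T_a)$. Conjugation by $\rho(f)$, for $f$ in the stabilizer of $a$, multiplies $t$ by a scalar $\chi(f)$, and $\chi$ is a homomorphism. The subgroup preserving the orientation of $a$ is a quotient of the mapping class group of a surface of genus $g-1\ge3$. That group is perfect \cite{Kor02}, so $\chi$ is trivial on this subgroup.

Let $b$ meet $a$ once. After rescaling, a lift $s$ of $\rho(T_b)$ satisfies $tst=sts$, and then $st^2s$ commutes with $t$. Since $T_bT_a^2T_b$ reverses the orientation of $a$, we get $\chi=1$. Thus $t_{f(a)}=\rho(f)t\rho(f)^{-1}$ is well defined and satisfies (T1).

Relation (T2) holds up to a scalar, which is the same for all lanterns because they form one orbit. The two sides have four and three factors respectively, so a common rescaling of the $t_c$ removes this scalar.
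\end{proof}

\section{Random weights}\label{sec:weights}

Throughout this section $g\ge4$, and $(t_c)$ is a twist family of diagonalizable operators on a vector space $V$ of finite dimension $n>0$. We assume that \emph{no nonzero vector is fixed by all $t_c$}.

Fix a cut system $(a_1,\dots,a_g)$. The operators $t_{a_i}$ form a commutative totally symmetric set, and $V$ is the direct sum of their joint eigenspaces $V_\lambda$, indexed by \emph{weights} $\lambda=(\lambda_1,\dots,\lambda_g)$. Define
\[
\PP(\lambda)=\frac{\dim V_\lambda}{n},\qquad \delta=\PP(\lambda_1\ne1).
\]
This distribution does not depend on the cut system. In particular it is invariant under permutations of the coordinates. When the family is unitary we also write
\[
\xi_i=|\lambda_i-1|,\qquad M_j=\max(\xi_1,\dots,\xi_j).
\]

Conditioning on the values of $\lambda_1,\dots,\lambda_j$ amounts to restricting to a joint eigenspace $W\ne0$ of $t_{a_1},\dots,t_{a_j}$. We write $\PP_W$ for the conditional probability. If $(a_1,\dots,a_j,u)$ is a cut system, then some mapping class fixes $a_1,\dots,a_j$ and takes $u$ to $a_{j+1}$. Its realization preserves $W$. Hence
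\begin{equation}\label{eq:same}
t_u|_W\ \text{is conjugate to}\ t_{a_{j+1}}|_W .
\end{equation}

\subsection{The lantern inequality}

\begin{lemma}\label{lem:lantern}
Let $1\le j\le g-2$, and let $W$ be as above.
\begin{enumerate}
\item If $\lambda_i\ne1$ on $W$ for some $i\le j$, then $\PP_W(\lambda_{j+1}\ne1)\ge1/6$.
\item If the family is unitary, then $\PP_W(\xi_{j+1}\ge M_j/6)\ge1/6$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $i\le j$ with $\lambda_i\neq1$ in case (1), and with $\xi_i=M_j$ in case (2). There is a lantern with boundary curve $a_i$ such that each of its other six curves $u$ extends $(a_1,\dots,a_j)$ to a cut system. Indeed, by change of coordinates we may place the lantern in three of the handles and the other $j-1\le g-3$ curves in the remaining handles. By (T2), $t_{a_i}$ is a product of the six operators $t_u^{\pm1}$.

Let $W_u$ be the fixed space of $t_u|_W$ in case (1). In case (2), let it be the sum of the eigenspaces of $t_u|_W$ whose eigenvalues are at distance less than $M_j/6$ from $1$. If the assertion fails, then by \eqref{eq:same} each $W_u$ has codimension less than $\frac16\dim W$. So the six subspaces share a vector $v\ne0$.

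In case (1) this gives $t_{a_i}v=v$, a contradiction. In case (2), unitarity gives the contradiction
\[
M_j\|v\|=\|t_{a_i}v-v\|\le\sum_u\|t_uv-v\|<M_j\|v\|.\qedhere
\]
\end{proof}

Apply the lemma $j$ times in succession, and then permute the coordinates. For $j\le g-2$ we obtain
\begin{align}
\PP(\lambda_1=\dots=\lambda_j=1,\ \lambda_{j+1}\ne1)&\le\delta\,(5/6)^j,\label{eq:lonely}\\
\PP(\xi_{j+1}>6M_j)&\le(5/6)^j,\label{eq:outlier}
\end{align}
the second inequality for unitary families and $j\ge1$.

\subsection{The trivial weight}

Put $\eta_g=(g+2)(5/6)^{g-2}$.

\begin{lemma}\label{lem:vacuum}
For $0\le j\le g-2$ we have $\PP(\lambda_1=\dots=\lambda_j=1)\le\eta_g+6\delta\,(5/6)^j$.
\end{lemma}

\begin{proof}
The Humphries generators of $\Mod_g$ are the twists about a chain $c_1,\dots,c_{2g}$ and one more curve $c_0$, which meets only $c_4$. We may take $a_i=c_{2i}$. Let $U$ be the common fixed space of $t_{a_1},\dots,t_{a_g}$.

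Let $c$ be one of the other $g+1$ Humphries curves. It meets one or two of the $a_i$, once each, so it forms a cut system with $g-2$ of the remaining $a_i$. Let $U'\supseteq U$ be the common fixed space of these $g-2$ twists. By \eqref{eq:lonely}, the vectors fixed by $t_c$ have codimension at most $(5/6)^{g-2}n$ in $U'$, and therefore also in $U$. The Humphries twists have no common nonzero fixed vector, since by (T1) they generate a group containing every $t_c$. Hence
\[
\dim U\le(g+1)(5/6)^{g-2}n .
\]

A weight with $\lambda_1=\dots=\lambda_j=1$ is either trivial, or has its first nontrivial coordinate in a position $i+1$ with $j\le i\le g-1$. By \eqref{eq:lonely}, the latter event has probability at most $\delta(5/6)^i$ if $i\le g-2$, and at most $(5/6)^{g-2}$ if $i=g-1$. Summing proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Taking $j=0$ in Lemma \ref{lem:vacuum} gives $\delta\ge(1-\eta_g)/6$. For $g\ge33$ we have $\eta_g\le1/7$, so $\delta\ge1/7$. This settles the eigenvalue $1$.

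If the $\theta$-eigenspace of $T$ has codimension less than $n/7$, then the seven twists of a lantern have a common $\theta$-eigenvector. Thus $\theta^4=\theta^3$, and $\theta=1$.
\end{proof}

\subsection{Weights near the trivial weight}

For trace estimates we must also rule out eigenvalues that are close to $1$ without being equal to it. We use the fact that $\Mod_g$ is perfect, in the spirit of the commutator estimates in the proof of Jordan's theorem.

\begin{proposition}\label{prop:gap}
There are absolute constants $\kappa,C>0$ such that, if the family is unitary and $1\le j\le g-3$, then
\[
\PP(M_j<\kappa)\le\eta_g+C\,(5/6)^j .
\]
\end{proposition}

\begin{proof}
Write $X_c=t_c-1$. In $S_3$, fix a lantern and a finite set of curves which contains its seven curves and is connected under the relation of meeting once. If $u,v$ meet once, expanding the braid relation expresses $X_u-X_v$ as a signed sum of monomials of degrees $2$ and $3$ in $X_u,X_v$. Expanding (T2) expresses
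\[
X_a+X_b+X_c+X_d-X_x-X_y-X_z
\]
as a signed sum of monomials of degrees $2$, $3$ and $4$. Combining these gives an identity
\begin{equation}\label{eq:quadratic}
X_a=\pm m_1\pm\dots\pm m_L ,
\end{equation}
valid in every twist family. Here $L$ is an absolute constant, and each $m_l$ is a monomial of degree between $2$ and $4$ in the $X_c$, for curves $c\subset S_3$. Put $\kappa=1/(216L)$.

Embed $S_3$ in $S_g$ away from $j$ handles containing $a_1,\dots,a_j$. Every curve of this subsurface extends $(a_1,\dots,a_j)$ to a cut system. Let $W$ be a joint eigenspace of $t_{a_1},\dots,t_{a_j}$ on which $0<M_j<\kappa$, and put
\[
p=\PP_W(\xi_{j+1}>6M_j).
\]
By \eqref{eq:same}, each $X_c|_W$ is the sum of an operator of norm at most $6M_j\le1$ and an operator of rank $p\dim W$. Substituting in \eqref{eq:quadratic} gives $X_a|_W=A+B$, where
\[
\|A\|\le36LM_j^2<M_j/6,\qquad \rank B\le4Lp\dim W .
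\]
The sum of the eigenspaces of $X_a|_W$ with eigenvalues of modulus at least $M_j/6$ therefore meets $\ker B$ trivially. By Lemma \ref{lem:lantern}(2) and \eqref{eq:same}, it has dimension at least $\frac16\dim W$. Hence $p\ge1/(24L)$.

Summing over all such $W$ and using \eqref{eq:outlier}, we find
\[
\PP(0<M_j<\kappa)\le24L\,\PP(\xi_{j+1}>6M_j)\le24L\,(5/6)^j .
\]
Lemma \ref{lem:vacuum} bounds $\PP(M_j=0)$, and the proposition follows with $C=24L+6$.
\end{proof}

\section{Twist families in infinite genus}\label{sec:factor}

Fix standard inclusions $S_g\subset S_{g+1}$, and let $S_\infty$ be the union. Mapping classes of $S_\infty$ are understood to have compact support. Twist families on $S_\infty$ are defined as before. We call such a family \emph{linear} if $T_c\mapsto t_c$ extends to a homomorphism on $\bigcup_g\Mod_g$.

To handle permutation representations we allow some extra data. A \emph{fixed point system} for a unitary twist family is a collection of commuting projections $p_c$, one for each curve, such that
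\[
t_cp_c=p_c,\qquad t_ap_bt_a^{-1}=p_{T_a(b)}
\]
for all curves, and
\begin{equation}\label{eq:triple}
p_ap_b=p_ap_c=p_bp_c\qquad\text{whenever $a,b$ meet once and $c=T_a(b)$.}
\end{equation}

In this section $\cN$ is a finite factor with normalized trace $\tau$, and $\|x\|_2=\tau(x^*x)^{1/2}$. We assume that $\cN$ is generated by a \emph{nontrivial} unitary twist family on $S_\infty$ together with a fixed point system, which may be zero. Let $\mu$ be the spectral measure of $t_c$ with respect to $\tau$, and let $z=\tau(t_c)$. Neither depends on $c$.

\begin{theorem}\label{thm:factor}
In this setting:
\begin{enumerate}
\item $|z|^2\le1/2$.
\item Every atom of $\mu$ has mass at most $3/4$.
\item If the family is linear, then $|z|^2\le1/3$.
\item $\tau(p_c)\le1/2$.
\end{enumerate}
\end{theorem}

\subsection{Independence}

For a compact subsurface $\Sigma$, let $\cN(\Sigma)$ be the von Neumann algebra generated by the $t_c$ and $p_c$ for the curves $c$ of $S_\infty$ that lie in $\Sigma$.

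\begin{lemma}\label{lem:indep}
Let $\Sigma,\Sigma'$ be disjoint compact connected subsurfaces whose union has connected complement. Then $\tau(xy)=\tau(x)\tau(y)$ for $x\in\cN(\Sigma)$ and $y\in\cN(\Sigma')$.
\end{lemma}

\begin{proof}
By the classification of surfaces, there are mapping classes $f_i$ which fix $\Sigma'$ pointwise and move $\Sigma$ off $S_i$. Put $x_i=\tilde f_ix\tilde f_i^{-1}$. Then $\tau(x_iy)=\tau(xy)$ for all $i$. Every weak cluster point of the bounded sequence $(x_i)$ commutes with all generators of $\cN$, so it is the scalar $\tau(x)$. Hence $\tau(x_iy)\to\tau(x)\tau(y)$.
\end{proof}

In particular the lemma applies to annular neighborhoods of two curves forming a cut system. We combine it with an elementary inequality.

\begin{lemma}\label{lem:three}
Let $e_1,e_2,e_3$ be commuting projections of trace $s$. Suppose that $e_1e_2=e_1e_3=e_2e_3$, and that this product has trace $s^2$. Then $s\le1/2$ or $s=1$.
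\end{lemma}

\begin{proof}
Call the product $q$. The projections $q,\ e_1-q,\ e_2-q,\ e_3-q$ are pairwise orthogonal. So $3s-2s^2\le1$, that is, $(1-s)(1-2s)\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:factor}(4)]
Put $s=\tau(p_c)$, and let $a,b$ meet once. For each $m$ there is a cut system $(b_1,\dots,b_m)$ all of whose curves meet $a$ once. By Lemma \ref{lem:indep} the elements $p_{b_i}-s$ are pairwise orthogonal in $L^2(\cN,\tau)$. Thus
\[
\Big\|\frac1m\sum_{i=1}^mp_{b_i}-s\Big\|_2\le m^{-1/2}.
\]
All the traces $\tau(p_ap_{b_i})$ equal $\tau(p_ap_b)$, so $\tau(p_ap_b)=s^2$. By \eqref{eq:triple} and Lemma \ref{lem:three}, either $s\le1/2$ or $s=1$. In the second case $t_c=1$ for all $c$, which we have excluded.
\end{proof}

\subsection{The projection attached to a curve}

\begin{construction}[A planar model]\label{con:model}
We build $S_\infty$ from the plane by removing pairs of small discs $D_i^+,D_i^-$ and gluing the two boundary circles of each pair. The indices, in order, are $a,b,1,2,3,\dots$. Place the discs $D_i^+$ in this order along a parabola. Place each $D_i^-$ next to $D_i^+$, outside the convex hull of all the discs $D_k^+$. We take the discs so small that the convex hull of any collection of the $D_i^+$ misses all other discs.

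For a finite nonempty set $I$ of indices, let $\gamma_I$ be the boundary of a thin neighborhood of the convex hull of the $D_i^+$ with $i\in I$. This curve is nonseparating. We write $t_I$ for $t_{\gamma_I}$, and denote unions by juxtaposition.

Call a triple $(I,J,K)$ of finite nonempty sets \emph{cyclic} if $I<J<K$ up to a cyclic permutation. Such a triple determines a lantern with boundary curves $\gamma_I,\gamma_J,\gamma_K,\gamma_{IJK}$ and interior curves $\gamma_{IJ},\gamma_{IK},\gamma_{JK}$. Any two of these labelled configurations differ by a mapping class. We orient the plane so that (T2) reads $t_It_Jt_Kt_{IJK}=t_{IJ}t_{IK}t_{JK}$. With the notation
\[
\beta(I,J)=\beta(J,I)=t_{IJ}\,t_I^{-1}t_J^{-1},
\]
this becomes
\begin{equation}\label{eq:push}
\beta(I,JK)=\beta(I,J)\,\beta(I,K).
\end{equation}
\end{construction}

The curves $\gamma_I,\gamma_J,\gamma_{IJ}$ bound a pair of pants with connected complement. Mapping classes act transitively on such pairs of pants, with any ordering of their boundary curves. It follows that the numbers
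\[
P=\tau(\beta(I,J)),\qquad P'=\tau\big(\beta(I,J)^*\beta(I,K)\big)
\]
do not depend on the cyclic triple $(I,J,K)$.

\begin{lemma}\label{lem:proj}
Let $I$ be one of $a,\ b,\ ab$. As $i\to\infty$, the unitaries $\beta(I,i)$ converge weakly to a projection $e_I$. Its trace is $P=P'$, it commutes with $t_I$, and
\[
\beta(I,i)\,e_I=e_I\,\beta(I,i)=e_I\quad(i\ge1),\qquad t_I^2e_I=e_I,\qquad\tau(t_Ie_I)=|z|^2 .
\]
\end{lemma}

\begin{proof}
Write $\beta_i=\beta(I,i)$. We have $\tau(\beta_i^*\beta_j)=P'$ whenever $i<j$. So the bounded sequence $(\beta_j)$ converges weakly in its closed span in $L^2(\cN,\tau)$. The limit $e$ lies in the unit ball of $\cN$, commutes with $t_I$, and satisfies
\[
\tau(e)=P,\qquad\tau(\beta_i^*e)=\tau(e^*e)=P'.
\]
For $i<j<k$ the triple $(I,i,jk)$ is cyclic, so \eqref{eq:push} gives $\tau(\beta_i^*\beta_j\beta_k)=P'$. Letting $k$, then $j$, then $i$ tend to infinity yields $\tau(e^*e^2)=\tau(e^*e)$. Therefore
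\[
\|e^2-e\|_2^2=\|e^2\|_2^2-\|e\|_2^2\le0 .
\]
Thus $e$ is an idempotent of norm at most $1$, hence a projection, and $P=P'$.

We shall repeatedly use the following remark: if $u$ is unitary and $\tau(ue)=\tau(e)$, then $\|ue-e\|_2=\|eu-e\|_2=0$. Taking $u=\beta_i^*$ gives $\beta_ie=e\beta_i=e$.

Exchanging the boundary curves $\gamma_i$ and $\gamma_{Ii}$ of the pair of pants shows that $\beta_i$ is conjugate to $t_it_I^{-1}t_{Ii}^{-1}=\beta_i^*t_I^{-2}$. In the limit $\tau(et_I^{-2})=\tau(e)$, so $t_I^2e=e$.

Finally $t_I\beta_i=t_{Ii}t_i^{-1}$, and $(\gamma_{Ii},\gamma_i)$ is a cut system. Lemma \ref{lem:indep} gives $\tau(t_I\beta_i)=|z|^2$, and we pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:factor}(1)]
Since $|z|^2=\tau(t_ae_a)\le P$, it suffices to prove $P\le1/2$.

For $i<j$, the pairs of pants supporting $\beta(a,j)$ and $\beta(b,i)$ are disjoint, and their union has connected complement. So these two operators commute, and their product has trace $P^2$. Letting $j$ and then $i$ tend to infinity shows that $e_a$ and $e_b$ commute, and that $\tau(e_ae_b)=P^2$.

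By \eqref{eq:push} for the cyclic triple $(i,a,b)$, we have $\beta(ab,i)=\beta(a,i)\beta(b,i)$. Multiply this on the left by $e_a$, or on the right by $e_b$, and pass to the limit. We obtain
\[
e_ae_{ab}=e_ae_b=e_{ab}e_b .
\]
This element is self-adjoint, so the three projections commute. Lemma \ref{lem:three} gives $P\le1/2$ or $P=1$.

Suppose that $P=1$. Then $\beta(a,b)=1$, so $t_{ab}=t_at_b$. Let $d$ be the curve formed by a short arc from $D_a^+$ to $D_a^-$. It meets $\gamma_I$ once if $a\in I$, and is disjoint from $\gamma_I$ otherwise. The braid relation between $t_d$ and $t_{ab}$ now reads
\[
t_b\,(t_dt_at_d)=t_b^2\,(t_at_dt_a).
\]
Hence $t_b=1$, contrary to the nontriviality of the family.
\end{proof}

\subsection{Eigenvalues}

By Lemma \ref{lem:proj}, the element
\[
e^+=\tfrac12(1+t_b)\,e_b
\]
is a projection with $t_be^+=e^+$ and $\tau(e^+)=\frac12(P+|z|^2)\ge|z|^2$.

Let $d$ be the curve used in the last proof, and let $\Sigma$ be a one-holed torus neighborhood of $\gamma_a\cup d$. The pairs of pants supporting the operators $\frac12(1+t_b)\beta(b,i)$ are disjoint from $\Sigma$. Applying Lemma \ref{lem:indep} and passing to the limit, we find that
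\begin{equation}\label{eq:eplus}
xe^+=e^+x\quad\text{and}\quad\tau(xe^+)=\tau(x)\,\tau(e^+)\qquad\text{for all }x\in\cN(\Sigma).
\end{equation}

\begin{lemma}\label{lem:atoms}
The projection $e^+$ commutes with $t_{ab}$, and $t_{ab}e^+=t_ae^+$. Every Borel subset $A$ of the circle satisfies $\mu(A)=0$ or $\mu(A)\ge|z|^2$.
\end{lemma}

\begin{proof}
The triple $(b,i,a)$ is cyclic, so $\tau(\beta(b,i)^*\beta(a,b))=P$. In the limit $\tau(e_b\,\beta(a,b))=\tau(e_b)$, and hence $\beta(a,b)e_b=e_b\beta(a,b)=e_b$. As $t_{ab}=\beta(a,b)t_at_b$, the first assertion follows.

Let $\phi$ be the indicator function of $A$. Then $\phi(t_a)e^+=\phi(t_{ab})e^+$, so
\[
\phi(t_a)\,e^+\le\phi(t_a)\,\phi(t_{ab}).
\]
The left side has trace $\mu(A)\tau(e^+)$ by \eqref{eq:eplus}. The right side has trace $\mu(A)^2$, because $(\gamma_a,\gamma_{ab})$ is a cut system. Thus $\mu(A)|z|^2\le\mu(A)^2$.
\end{proof}

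\begin{proof}[Proof of Theorem \ref{thm:factor}(2)]
Suppose that $\mu$ has an atom of mass greater than $3/4$. Then $|z|>1/2$. The complement of the atom has mass less than $1/4<|z|^2$, so it is null by Lemma \ref{lem:atoms}. All $t_c$ are then the same scalar, and the family is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:factor}(3)]
Suppose that the family is linear and that $|z|^2>1/3$. By Lemma \ref{lem:atoms}, the support of $\mu$ has at most two points. It contains $1$ because $e^+\ne0$, and it is not a single point. So $t_c$ has exactly two eigenvalues $1$ and $\theta$, with masses $m$ and $1-m$ in $(1/3,2/3)$. We have
\[
|z|^2=1-2m(1-m)(1-\operatorname{Re}\theta),\qquad\tfrac29<m(1-m)\le\tfrac14 .
\]
Together with $1/3<|z|^2\le1/2$, this gives
\begin{equation}\label{eq:angle}
-\tfrac12<\operatorname{Re}\theta\le0 .
\end{equation}

The unitaries $t_a$ and $t_d$ satisfy the braid relation and a quadratic equation, so they generate a $C^*$-algebra of dimension at most $6$. It is not commutative: otherwise $t_a=t_d$, and all $t_c$ would be equal. So it has a summand isomorphic to $M_2(\C)$, with unit $w$ say. In this summand $t_a$ and $t_d$ are conjugate and nonscalar, so both have determinant $\theta$. The central element $(t_at_dt_a)^2$ is a scalar matrix of determinant $\theta^6$. Therefore
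\[
(t_at_dt_a)^4\,w=\theta^6w .
\]

The curves $\gamma_a,\ d,\ \gamma_{ab}$ form a chain. One boundary component of its regular neighborhood is $\gamma_b$; call the other $b'$. It is homologous to $\gamma_b$, hence nonseparating. Since the family is linear, the chain relation holds:
\[
(t_at_dt_{ab})^4=t_bt_{b'}.
\]
Multiply it by $we^+$. By \eqref{eq:eplus} and Lemma \ref{lem:atoms}, we get $t_{b'}\,we^+=\theta^6\,we^+$. Moreover $\tau(we^+)=\tau(w)\tau(e^+)>0$. So $\theta^6$ is an eigenvalue of $t_{b'}$, and $\theta^6\in\{1,\theta\}$. But no fifth or sixth root of unity satisfies \eqref{eq:angle}.
\end{proof}

\section{Bounds in large genus}\label{sec:proofs}

\subsection{Passing to the limit}

\begin{proof}[Proof of the bounds in Theorems \ref{thm:unitary} and \ref{thm:perm}]
Suppose that one of the four bounds fails, for a fixed $\epsilon>0$, along a sequence of representations $V_k$ of genus $g_k\to\infty$.

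In the case of Theorem \ref{thm:unitary}, we equip $V_k$ with the twist family of Lemma \ref{lem:lift}, or with $t_c=\rho(T_c)$ for part (3), and we put $p_c=0$. The quantities to be bounded do not depend on the choice of lift. As $V_k$ is irreducible of dimension greater than $1$, no nonzero vector is fixed by all $t_c$, and Proposition \ref{prop:gap} applies.

In the case of Theorem \ref{thm:perm}, we take $V_k=\C^{X_k}$, and we let $p_c$ be the coordinate projection onto the points fixed by $T_c$. Relation \eqref{eq:triple} holds because each of its three twists lies in the group generated by the other two. Proposition \ref{prop:gap} applies to the orthogonal complement of the constants. The constants are asymptotically negligible, because $|X_k|\to\infty$. Indeed, if two twists of a cut system acted in the same way, then by change of coordinates so would the twists of any cut system of length two. Two curves meeting once form cut systems with a common third curve, so all twists would act in the same way, and the action would be trivial. Hence $|X_k|!\ge g_k$.

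In both cases, therefore, the weight distributions $\PP_k$ of the $V_k$ satisfy
\begin{equation}\label{eq:limitgap}
\limsup_{k\to\infty}\ \PP_k(M_j<\kappa)\le C\,(5/6)^j\qquad\text{for every }j\ge1 .
\end{equation}

Form the tracial ultraproduct of the algebras $\operatorname{End}(V_k)$, with their normalized traces, along a nonprincipal ultrafilter. Each curve of $S_\infty$ lies in $S_{g_k}$ for all large $k$. We thus obtain a unitary twist family on $S_\infty$ with a fixed point system. The family is linear if the $V_k$ are linear representations. Let $\cN$ be the von Neumann algebra that these elements generate, and let $\tau$ be its trace.

The algebra $\cN$ has separable predual. It therefore decomposes as a direct integral of finite factors $(\cN_x,\tau_x)$ over a probability space, with $\tau=\int\tau_x\,dx$; see \cite[Chapter IV]{Tak}. There are only countably many generators and relations. So almost every $\cN_x$ is generated by a unitary twist family with a fixed point system, and the family is linear if the original one is.

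We claim that this family is nontrivial for almost every $x$. The set where it is trivial corresponds to a central projection $r\in\cN$ with $t_cr=r$ for all $c$. Choose a continuous function $\phi$ from the circle to $[0,1]$, with $\phi(1)=1$ and $\phi(\lambda)=0$ for $|\lambda-1|\ge\kappa$. For any cut system $(a_1,\dots,a_j)$, inequality \eqref{eq:limitgap} gives
\[
\tau(r)\le\tau\big(\phi(t_{a_1})\cdots\phi(t_{a_j})\big)\le C\,(5/6)^j .
\]
Letting $j\to\infty$ shows that $r=0$, as claimed.

Theorem \ref{thm:factor} now applies to almost every $\cN_x$. Integrating, we find that $|\tau(t_c)|\le1/\sqrt2$, that $|\tau(t_c)|\le1/\sqrt3$ in the linear case, and that $\tau(p_c)\le1/2$. These three numbers are the ultralimits of the corresponding quantities for the $V_k$. This rules out a failure of Theorem \ref{thm:unitary}(1), Theorem \ref{thm:unitary}(3) or Theorem \ref{thm:perm}.

Integrating also shows that the spectral measure of $t_c$ has no atom of mass greater than $3/4$. Suppose that in each $V_k$ the twist has an eigenvalue $\theta_k$ of multiplicity greater than $(3/4+\epsilon)\dim V_k$. The spectral measures converge weakly along the ultrafilter, so the limit measure gives mass at least $3/4+\epsilon$ to the ultralimit of the $\theta_k$. This contradiction proves Theorem \ref{thm:unitary}(2).
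\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:width}]
The group $Q$ is perfect, so its nontrivial irreducible characters $\chi$ have degree greater than $1$. The nontrivial eigenvalues of the walk are the ratios $\chi(T)/\chi(1)$. For large $g$ these have modulus at most $3/5$, by Theorem \ref{thm:unitary}(3). By Fourier inversion, the probability that the walk is at $h\in Q$ after $k$ steps is
\[
\frac1{|Q|}\sum_\chi\chi(1)\,\overline{\chi(h)}\Big(\frac{\chi(T)}{\chi(1)}\Big)^k\ \ge\ \frac1{|Q|}\Big(1-|Q|\,(3/5)^k\Big).
\]
Since $2\ln(5/3)>1$, this is positive for $k\ge2\ln|Q|$.
\end{proof}

\subsection{Extremal examples}

The following examples show that the constants are optimal, which completes the proofs of Theorems \ref{thm:unitary} and \ref{thm:perm}. All of them factor through the mapping class group of the closed surface.

\begin{example}[Homology modulo $2$]
The group $\Mod_g$ is transitive on the $2^{2g}-1$ nonzero elements of $H_1(S_g;\F_2)$. The twist $T$ acts as an involution with $2^{2g-1}-1$ fixed points, so its fixed point ratio tends to $1/2$. On the functions of sum zero, the proportion occupied by the $1$-eigenspace of $T$ tends to $3/4$. Some irreducible constituent has at least the same proportion.
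\end{example}

\begin{example}[The Weil representation modulo $3$]
The Weil representation of $\Sp_{2g}(\F_3)$ on the functions on $\F_3^g$ is the sum of two irreducible representations, of dimensions $(3^g\pm1)/2$ \cite{Ger}. A suitable transvection acts as multiplication by $\omega^{x_1^2}$, where $\omega$ is a primitive cube root of unity. Its normalized trace has modulus $|1+2\omega|/3=1/\sqrt3$. So one of the two constituents has character ratio of modulus at least $1/\sqrt3$.
\end{example}

\begin{example}[The $\mathrm{SU}(2)$ theory at level one]
This quantum representation is a projective unitary representation of dimension $2^g$ \cite{BHMV}, and it is irreducible \cite{Rob}. Up to a scalar and complex conjugation, $T$ has eigenvalues $1$ and $i$ with equal multiplicities. Its normalized trace has modulus $1/\sqrt2$.
\end{example}

\begin{thebibliography}{BHMV95}

\bibitem[BHMV95]{BHMV}
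C.~Blanchet, N.~Habegger, G.~Masbaum, and P.~Vogel.
Topological quantum field theories derived from the Kauffman bracket.
\emph{Topology}, 34:883--927, 1995.

\bibitem[Bre26]{Bre}
T.~Brevidelli.
On the kernels of mapping class group representations of dimension at most $g(g-1)$.
Preprint, arXiv:2612.01997, 2026.

\bibitem[CS22]{CS}
N.~Caplinger and N.~Salter.
Totally symmetric sets in the general linear group.
Preprint, 2022.

\bibitem[FH13]{FH}
J.~Franks and M.~Handel.
Triviality of some representations of $\mathrm{MCG}(S_g)$ in $\GL(n,\C)$, $\mathrm{Diff}(S^2)$ and $\mathrm{Homeo}(\mathbb T^2)$.
\emph{Proc. Amer. Math. Soc.}, 141:2951--2962, 2013.

\bibitem[FM12]{FM}
B.~Farb and D.~Margalit.
\emph{A primer on mapping class groups}.
Princeton University Press, 2012.

\bibitem[G\'er77]{Ger}
P.~G\'erardin.
Weil representations associated to finite fields.
\emph{J. Algebra}, 46:54--101, 1977.

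\bibitem[Glu95]{Gluck}
D.~Gluck.
Sharper character value estimates for groups of Lie type.
\emph{J. Algebra}, 174:229--266, 1995.

\bibitem[GM98]{GM}
R.~Guralnick and K.~Magaard.
On the minimal degree of a primitive permutation group.
\emph{J. Algebra}, 207:127--145, 1998.

\bibitem[KM19]{KM}
K.~Kordek and D.~Margalit.
Homomorphisms of commutator subgroups of braid groups.
Preprint, arXiv:1910.06941, 2019.

\bibitem[Kor02]{Kor02}
M.~Korkmaz.
Low-dimensional homology groups of mapping class groups: a survey.
\emph{Turkish J. Math.}, 26:101--114, 2002.

\bibitem[Kor23]{Kor23}
M.~Korkmaz.
Low-dimensional linear representations of mapping class groups.
\emph{J. Topol.}, 16, 2023.

\bibitem[KSZZ25]{KSZZ}
J.~Kaufmann, N.~Salter, Z.~Zhang, and X.~Zhong.
Linear representations of the mapping class group of dimension at most $3g-3$.
Preprint, arXiv:2507.11365, 2025.

\bibitem[KW26]{KW}
I.~Kim and X.~Wan.
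Dimensions and rigidity of complex representations of mapping class groups.
Preprint, arXiv:2612.25682, 2026.

\bibitem[Ols90]{Ol}
G.~Olshanski.
Unitary representations of $(G,K)$-pairs connected with the infinite symmetric group $S(\infty)$.
\emph{Leningrad Math. J.}, 1:983--1014, 1990.

\bibitem[Rob01]{Rob}
J.~Roberts.
Irreducibility of some quantum representations of mapping class groups.
\emph{J. Knot Theory Ramifications}, 10:763--767, 2001.

\bibitem[Tak79]{Tak}
M.~Takesaki.
\emph{Theory of operator algebras I}.
Springer, 1979.

\bibitem[Tho64]{Thoma}
E.~Thoma.
Die unzerlegbaren, positiv-definiten Klassenfunktionen der abz\"ahlbar unendlichen, symmetrischen Gruppe.
\emph{Math. Z.}, 85:40--61, 1964.

\bibitem[Vaf88]{Vafa}
C.~Vafa.
Toward classification of conformal theories.
\emph{Phys. Lett. B}, 206:421--426, 1988.

\end{thebibliography}

\end{document}
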